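\documentclass[12pt]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}

\renewcommand{\H}{\mathbb H}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cD}{\mathcal D}
\newcommand{\val}{\operatorname{val}}
\newcommand{\eps}{\epsilon}
\newcommand{\de}{\delta}
\newcommand{\De}{\Delta}
\newcommand{\Si}{\Sigma}

\begin{document}

\begin{abstract}
Cheeger and Kleiner proved that a Lipschitz map from the Heisenberg group to
$L^1$ collapses the center at almost every point. Their proof starts from a
measure on the set of all cuts of the domain. We show that the theorem holds
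for maps into any metric space which carries consistent cut measures on its
five-point subsets. The number five is optimal. We also obtain sharp rates.
A ball of radius $R$ in the $3$-dimensional integer Heisenberg group needs
distortion of order $(\log R)^{1/4}$ to embed in such a space. In the higher
Heisenberg groups the order is $(\log R)^{1/2}$, if five points are replaced
by seventeen. Thus the Heisenberg counterexample to the Goemans-Linial
conjecture is detected at full strength by a fixed level of the
Sherali-Adams hierarchy.
\end{abstract}

\title[Center collapse from five points]{Center collapse in the Heisenberg
group, and cut measures on five points}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

{\small\tableofcontents}

\section{Introduction}

\subsection{Overview}
Let $\H=\H^n$ be the Heisenberg group of dimension $2n+1$, with its
Carnot-Carath\'eodory metric $d$. The center collapse theorem of Cheeger and
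Kleiner \cite{CK1} says that a Lipschitz map $f:\H\to L^1$ satisfies
$\|f(gx)-f(x)\|=o(d(gx,x))$ for almost every $x$, as $g$ tends to the identity
in the center. Hence $\H$ does not bi-Lipschitz embed in $L^1$. Lee and Naor
\cite{LN} showed that $d$ is bi-Lipschitz to a metric of negative type, so
this gives a counterexample to the Goemans-Linial conjecture.

In this paper we ask how much of the structure of $L^1$ the theorem needs.
A metric induced by a map to $L^1$ is a superposition of cuts. We assume only
that such a superposition is given on each set of at most $k$ points, and that
these agree on overlaps. We prove that center collapse follows from this
assumption if and only if $k\geq5$.

\subsection{Earlier work}
The proof in \cite{CK1} applies the structure theorem for sets of finite
perimeter \cite{FSS} to each cut. A second proof \cite{CK2} combines metric
differentiation \cite{Pau} with a classification of monotone sets; see also
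\cite{LR}. That proof was made quantitative in \cite{CKN}, and the sharp rates
were found by Naor and Young \cite{NY1,NY2}, using corona decompositions.
Nonembeddability in $L^1$ was extended to all nonabelian Carnot groups in
\cite{EGLNN}, and the structure theorem has recently been extended to these
groups \cite{Blow}. All of these arguments study a cut as a subset of the
whole group. Under our hypothesis there need be no such subsets.

\subsection{Cut measures of finite level}

\begin{definition}
A {\it cut measure of level $k$} on a set $X$ assigns to each $S\subset X$
with $|S|\leq k$ a finite nonnegative measure $\Si_S$ on the proper nonempty
subsets of $S$. For $S'\subset S$, we require that $\Si_{S'}$ be the
pushforward of $\Si_S$ under $E\mapsto E\cap S'$, with the mass on $\emptyset$
and $S'$ discarded. For $k\geq3$, the total mass of $\Si_{\{x,y\}}$ defines a
pseudometric $d_\Si(x,y)$. A pseudometric {\it has level $k$} if it is of this
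form.
\end{definition}

These are the constraints of the Sherali-Adams relaxation \cite{SA} of the
sparsest cut problem; see \cite{CMM}. Subsets of $L^1$ have every level. For
fixed $k$, the integrality gaps of \cite{CMM} show that finite spaces of level
$k$ can have arbitrarily large $L^1$ distortion.

Every metric space has level $4$. Indeed, each four-point metric is a
superposition of cuts \cite{DL}, which we may take invariant under
complementation, and on at most three points such a measure is determined by
the distances.

For odd $N\geq3$, the {\it wheel inequality} $(W_N)$ for a pseudometric $\rho$
is the condition that for all points $p,q,a_1,\ldots,a_N$, with $a_{N+1}=a_1$,
\begin{equation}
\label{wheel}
\rho(p,q)+\sum_{j=1}^N\rho(a_j,a_{j+1})
\leq\sum_{j=1}^N\big(\rho(p,a_j)+\rho(q,a_j)\big)\,.
\end{equation}
This is the bicycle odd wheel inequality of Barahona and Mahjoub \cite{BM}.
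Level $5$ implies $(W_N)$ for every odd $N$; see Lemma \ref{fivewheel}.

\subsection{Differentiation}
Let $\pi:\H\to\R^{2n}$ be the quotient by the center. Our main theorem is the
following.

\begin{theorem}[Center collapse at level five]
\label{main}
Let $Y$ be a metric space of level $5$, or more generally one which satisfies
$(W_N)$ for infinitely many odd $N$. Let $\Omega\subset\H$ be measurable and
let $f:\Omega\to Y$ be Lipschitz. Then for almost every $x\in\Omega$ there is
a seminorm $\|\cdot\|_x$ on $\R^{2n}$ such that, as $y,y'\to x$ in $\Omega$,
\begin{equation}
\label{diff}
d^Y(f(y),f(y'))=\|\pi(y)-\pi(y')\|_x+o\big(d(x,y)+d(x,y')\big)\,.
\end{equation}
In particular, $d^Y(f(gx),f(x))=o(d(gx,x))$ as $g$ tends to the identity in
the center, with $gx\in\Omega$.
\end{theorem}

The case $Y=L^1$ contains the center collapse theorem of \cite{CK1}. The
corresponding statement for maps of bounded variation is Corollary \ref{bv}.
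Level $5$ cannot be replaced by level $4$, as the identity map of $\H$ shows.
By \cite{LN}, level $4$ and negative type together do not suffice either.

\subsection{Sharp distortion bounds}
Let $\Gamma_R$ be the ball of radius $R$ in a Cayley graph of the integer
Heisenberg group $\Gamma\subset\H^n$. We give it the metric $d$, which is
bi-Lipschitz to the word metric. Let $D_k(\Gamma_R)$ be the least $D$ for which
some $\rho$ of level $k$ satisfies $d/D\leq\rho\leq d$ on $\Gamma_R$. This is
nondecreasing in $k$, and at most the $L^1$ distortion of $\Gamma_R$.

\begin{theorem}
\label{rates}
For $R\geq2$, with constants independent of $R$ and $k$:

\noindent {\rm 1)} If $n=1$ and $k\geq5$, then
$D_k(\Gamma_R)\asymp(\log R)^{1/4}$.

\noindent {\rm 2)} If $n\geq2$ and $k\geq17$, then
$D_k(\Gamma_R)\asymp(\log R)^{1/2}$.
\end{theorem}

The upper bounds are known, since $\Gamma_R$ embeds in $L^1$ with distortion
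$O((\log R)^{1/2})$ for all $n$ \cite{Ass}, and with distortion
$O((\log R)^{1/4})$ for $n=1$ \cite{NY2}. Our lower bounds strengthen the
$L^1$ distortion lower bounds of \cite{NY1,NY2}, and are proved without using
them.

Given nonnegative weights $c,w$ on the pairs of a finite set, and a cone of
pseudometrics, minimize $\sum c\rho/\sum w\rho$ over the cone. The $L^1$
metrics give the sparsest cut value $\val_{L^1}$. The metrics of negative type
give the Goemans-Linial value $\val_{\rm GL}$. The metrics of level $k$ give
the value $\val_k$ of a linear program of polynomial size.

\begin{corollary}
\label{sparsest}
For $n\geq2$ there are weights on $\Gamma_R$ for which
$$
\val_{17}\asymp\val_{L^1}\asymp1\,,\qquad
\val_{\rm GL}\lesssim(\log R)^{-1/2}\,.
$$
\end{corollary}

By contrast, the first counterexample to the Goemans-Linial conjecture
\cite{KV} leads to integrality gaps which persist at every fixed level
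\cite{KS,RS}.

\subsection{Indication of proof}
As in \cite{CK2}, we begin with metric differentiation. After blowing up and
averaging over rotations, we may assume that $\rho$ is a multiple of the
Euclidean distance on every horizontal line. We then apply (\ref{wheel}) to
one configuration. The points $p,q$ lie on the center, at heights $0$ and
$1/N$. The $a_j$ form a regular star polygon on the horizontal unit circle
about $p$, in which consecutive vertices are nearly antipodal. All of the long
distances are then controlled up to $O(N^{-2})$, and we get
$\rho(p,q)\lesssim N^{-1}$. However, $d(p,q)\asymp N^{-1/2}$. If horizontal
distances are only known up to $\eps$, the bound becomes $N^{-1}+N\eps$. This
gives the exponent $1/4$.

For the exponent $1/2$ we work in $\H^1\times\R\subset\H^2$. Think of a cut as
the region above the graph of a function $\psi$ on $\H^1$. If the cut is
monotone, then $\psi$ is affine on horizontal lines. A configuration of nine
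points and five lines then forces $\psi$ to be affine on vertical lines as
well. We turn this into a statement about seventeen points at a time, and
count the ways in which it can fail. Three-dimensional Heisenberg subgroups of
$\H^2$ also play a central role in \cite{NY1}. For related uses of lines and
horizontally affine functions, see \cite{CK2,LS,LMR}.

\subsection{Organization of the paper}
Section \ref{prelim} contains background material. In Section \ref{wheels} we
prove the wheel inequalities and apply them in $\H^1$. In Section
\ref{averaging} we make a cut measure on $\Gamma_R$ almost invariant. Section
\ref{vertical} contains the estimate in $\H^2$. The theorems are proved in
Section \ref{proofs}. Theorem \ref{main} uses only Sections \ref{prelim} and
\ref{wheels}.

\section{Preliminaries}
\label{prelim}

\subsection{The Heisenberg group}
We identify $\R^{2n}$ with $\C^n$, and write $\H=\C^n\times\R$, with product
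$$
(v,z)(v',z')=\big(v+v',\,z+z'+\tfrac12\omega(v,v')\big)\,,\qquad
\omega(v,v')=\operatorname{Im}\sum_j\bar v_jv_j'\,.
$$
The identity is $e$, and the dilations are
$S_\lambda(v,z)=(\lambda v,\lambda^2z)$. The group $U(n)$ acts on the first
factor by isometric automorphisms which fix the center. A {\it rigid motion}
is such a map followed by a left translation.

The pair $(v,z),(v',z')$ is {\it horizontal} if $z'-z=\frac12\omega(v,v')$. In
this case its distance is $|v-v'|$, and the affine line through it is a
horizontal line. Rigid motions act transitively on horizontal pairs at a given
distance. A {\it horizontal triple} consists of three points in order on a
horizontal line. On the center, $d(e,(0,z))=2\sqrt{\pi|z|}$.

We use the following theorem of Pauls \cite{Pau}; see also
\cite[Theorem 2.5]{CK2}.

\begin{theorem}
\label{pauls}
Let $f:\H\to Y$ be a Lipschitz map to a metric space, and put
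$$
\rho_{x,r}(y,y')=r^{-1}d^Y\big(f(xS_ry),f(xS_ry')\big)\,.
$$
For almost every $x$ there is a seminorm $\|\cdot\|_x$ on $\R^{2n}$ such that
$\rho_{x,r}(y,y')\to\|\pi(y)-\pi(y')\|_x$ as $r\to0$, for all horizontal pairs
$y,y'$.
\end{theorem}

\subsection{Events and their masses}
Let $\Si$ be a cut measure of level $k$ on $X$. We may and will assume that it
is invariant under complementation. Cut measures of level $k$ can be added,
and pulled back by arbitrary maps.

An {\it event} $P$ is a Boolean combination of statements ``$x\in E$'' about
at most $k$ points, which is false for $E=\emptyset$ and for $E=X$. Its {\it
mass} $m(P)$ is the $\Si_S$-measure of the set of $E\subset S$ satisfying $P$.
Here $S$ is any set of at most $k$ points containing those of $P$; the choice
does not matter. We write $PQ$ for the conjunction of two conditions.

We will constantly use the following rule. If a linear inequality between
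indicator functions of events holds for every $E$, and involves at most $k$
points altogether, then it holds for their masses.

Let $F(x,y)$ be the event ``$x\notin E$, $y\in E$''. If $P$ involves at most
$k-3$ points, then by induction on $l$,
\begin{equation}
\label{chain}
m\big(PF(y_0,y_l)\big)\leq\sum_{i=1}^lm\big(PF(y_{i-1},y_i)\big)\,.
\end{equation}
Let $\De(x,y,z)$ be the event that $E$ separates $y$ from both $x$ and $z$.
When it occurs, we say that the triple is {\it broken}. We have
\begin{equation}
\label{defect}
2m(\De(x,y,z))=d_\Si(x,y)+d_\Si(y,z)-d_\Si(x,z)\,.
\end{equation}

\section{Wheels}
\label{wheels}

\subsection{The wheel inequalities}
It is known that the wheel inequalities hold at a low level of the
lift-and-project hierarchies for the cut polytope; see \cite{Lau}. We give a
proof in the form that we need.

\begin{lemma}
\label{fivewheel}
A pseudometric $\rho$ of level $5$ satisfies $(W_N)$ for all odd $N\geq3$.
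\end{lemma}

\begin{proof}
Let $P$ be the event that $E$ separates $p$ from $q$. Let $\theta(a,b)$ be the
mass of the event that $P$ holds and $E$ separates $a$ from $b$. For any three
points $a,b,c$, the rule applied to $\{p,q,a,b,c\}$ gives the triangle
inequality for $\theta$, and also
$$
\theta(a,b)+\theta(b,c)+\theta(a,c)\leq2\rho(p,q)\,.
$$
Put $e_j=\rho(p,q)-\theta(a_j,a_{j+1})$. The last inequality says that
$\theta(a_j,a_{j+2})\leq e_j+e_{j+1}$. As $N$ is odd, it follows that
$\theta(a_1,a_N)\leq e_1+\cdots+e_{N-1}$. Hence
$$
\rho(p,q)=\theta(a_N,a_1)+e_N\leq e_1+\cdots+e_N\,.
$$
Now $e_j$ is the mass of the event that $P$ holds and $a_j,a_{j+1}$ are on the
same side of $E$. In that case one of $p,q$ is on the other side, so
$$
e_j\leq m(\De(a_j,p,a_{j+1}))+m(\De(a_j,q,a_{j+1}))\,.
$$
Summing and using (\ref{defect}), we get (\ref{wheel}).
\end{proof}

\subsection{A wheel in the Heisenberg group}

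\begin{proposition}
\label{star}
Let $\rho$ be a pseudometric on $B_5(e)\subset\H^1$ which satisfies $(W_N)$.
Let $\sigma,\eps\geq0$, and suppose that $|\rho-\sigma d|\leq\eps$ on all
horizontal pairs with $\frac12\leq d\leq4$. Then
$$
\rho\big(e,(0,1/N)\big)\leq\frac{12\sigma}{N}+5N\eps\,.
$$
\end{proposition}

\begin{proof}
Put $p=e$, $q=(0,1/N)$ and $a_j=(\zeta^j,0)$, where $\zeta=-\exp(i\pi/N)$.
Since $N$ is odd, $\zeta^N=1$. The pair $p,a_j$ is horizontal, so
\begin{equation}
\label{spoke1}
\rho(p,a_j)\leq\sigma+\eps\,.
\end{equation}
The point $\big(\zeta^j(\frac12+\frac{2i}{N}),\frac1N\big)$ forms a horizontal
pair with each of $q$ and $a_j$. Both pairs have distance
$(\frac14+\frac4{N^2})^{1/2}\leq\frac12+\frac4{N^2}$. Hence
\begin{equation}
\label{spoke2}
\rho(q,a_j)\leq\sigma(1+8N^{-2})+2\eps\,.
\end{equation}

Let $\beta=\pi/(2N)$. After a rotation, $a_j$ and $a_{j+1}$ are the two points
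$(\pm\cos\beta+i\sin\beta,0)$. The point $(3,-\frac32\sin\beta)$ forms a
horizontal pair with each of them. The two distances lie in $[2,4]$, and are
$$
\sqrt{10+6\cos\beta}\geq3+\cos\beta\,,\qquad
\sqrt{10-6\cos\beta}\leq2+\tfrac32(1-\cos\beta)\,.
$$
Their difference is at least $2-\frac54\beta^2\geq2-4N^{-2}$. By the triangle
inequality,
\begin{equation}
\label{rim}
\rho(a_j,a_{j+1})\geq\sigma(2-4N^{-2})-2\eps\,.
\end{equation}
Now substitute (\ref{spoke1}), (\ref{spoke2}) and (\ref{rim}) in
(\ref{wheel}).
\end{proof}

\section{Almost invariant cut measures}
\label{averaging}

In this section we average a cut measure over rigid motions and scales. This
is a standard device; compare \cite{ANT}. Here and in the next section, $R$ is
large and
$$
\eps=1/\log R\,.
$$
Implied constants depend only on $n$ and the generating set of $\Gamma$.

\begin{lemma}
\label{avg}
Suppose that $\Gamma_R$ carries a cut measure of level $k$ whose metric lies
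between $d/D$ and $d$. Then there is a cut measure of level $k$ on
$B_{100}(e)\subset\H$, with masses $m$ and metric $\rho$, which has the
following properties whenever the points involved lie in $B_{100}(e)$.

\noindent {\rm 1)} $(d-\eps^{10})/D\leq\rho\leq d+\eps^{10}$.

\noindent {\rm 2)} $|m(\Phi P)-m(P)|\leq\eps^{10}$ for each event $P$ and each
rigid motion $\Phi$.

\noindent {\rm 3)}
$|\rho(S_\lambda x,S_\lambda y)-\lambda\rho(x,y)|\lesssim\eps\,(d(x,y)+\eps)$
for $\frac1{100}\leq\lambda\leq100$.
\end{lemma}

\begin{proof}
For a small constant $c>0$ there is a measurable map
$\nu:B_{2cR}(e)\to\Gamma_R$ which moves points a bounded distance. Choose
independently and uniformly $g\in B_{cR}(e)$, $A\in U(n)$ and
$\log r\in[\frac14\log R,\frac12\log R]$. Pull back the given cut measure by
$x\mapsto\nu(gS_rAx)$, divide by $r$, and take the expectation.

The estimate in 1) holds for each choice of $(g,A,r)$, since the rounding
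error is $O(1/r)=O(R^{-1/4})$. In particular, for each choice every event has
bounded mass, because an event forces some pair of its points to be separated.

Let $\Phi(x)=g'A'x$. Replacing $P$ by $\Phi P$ replaces $A$ by $AA'$, and
multiplies $g$ on the right by $S_rAg'$. This moves $g$ a distance $O(r)$, so
it changes the law of $(g,A,r)$ by $O(R^{-1/2})$ in total variation. This
proves 2). Finally, $\lambda^{-1}\rho(S_\lambda x,S_\lambda y)$ is given by
the same expectation as $\rho(x,y)$, with $\log r$ shifted by $\log\lambda$.
The shift changes the law by $O(\eps)$, which proves 3).
\end{proof}

By 2), the value of $\rho$ on a horizontal pair depends only on its distance,
up to $\eps^{10}$. So by 3), there is $\sigma\in[0,2]$ such that
\begin{equation}
\label{speed}
\rho=\sigma d+O(\eps)\quad
\text{on horizontal pairs with }\tfrac12\leq d\leq4\,.
\end{equation}
Similarly, let $\eps\leq\ell\leq50$, and let $x,y,z$ be a horizontal triple
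whose mutual distances lie in $[\ell/100,\ell]$. Comparing each of the three
pairs with a horizontal pair at distance $\ell$, and using (\ref{defect}), we
get
\begin{equation}
\label{broken}
m(\De(x,y,z))\lesssim\eps\ell\,.
\end{equation}

\section{Controlling broken vertical triples}
\label{vertical}

In this section $n\geq2$, $k=17$, and $m,\rho$ are as in Lemma \ref{avg}. We
prove the following.

\begin{proposition}
\label{fivedim}
$\rho(e,(0,1))\lesssim\sqrt\eps$.
\end{proposition}

\subsection{Nine points and five lines}
The subspace $\C\times\R\subset\C^2$ and the center generate a subgroup
$\H^1\times\R$ of $\H$. We write $x_t$ for its element $(x,t)$, and call $t$
the {\it height}. Changing all heights by a constant, or changing their signs,
is the restriction of a rigid motion.

In $\H^1=\R^2\times\R$, consider the points
$$
\begin{gathered}
p=(0,0,-1),\qquad o=(0,0,0),\qquad q=(0,0,1),\\
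a^\pm=(\pm2,0,-1),\qquad b^\pm=(0,\pm2,1),\qquad c^\pm=(\pm1,\pm1,0)\,.
\end{gathered}
$$
Each of
\begin{equation}
\label{lines}
a^+p\,a^-,\qquad b^+q\,b^-,\qquad a^+c^+b^+,\qquad a^-c^-b^-,\qquad c^+o\,c^-
\end{equation}
is a horizontal triple whose middle point is the midpoint. If its points are
given heights in arithmetic progression, we get a horizontal triple in $\H$,
which we call a {\it lift}. All heights below lie in $[-8,8]$. By
(\ref{broken}), each lift is broken with mass $O(\eps)$.

Let $T$ be the event ``$p_0,q_0\in E$, $o_0\notin E$''. By (\ref{defect}),
complementation invariance and Lemma \ref{avg},
$$
4m(T)=(2-\sqrt2)\,\rho(e,(0,1))+O(\eps)\,.
$$
Fix a power of two $\eta\in[\sqrt\eps,2\sqrt\eps]$. It suffices to show that
\begin{equation}
\label{goal}
m(T)\lesssim\eta+\eps/\eta\,.
\end{equation}

For $I=[s,t]$, we call the event $F_x(I)=F(x_s,x_t)$ a {\it flip} over $x$. An
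{\it $a$-chord of height $h$} is a pair $a^+_s,a^-_{s'}\in E$ with $s+s'=2h$.
We define $b$-chords in the same way. The last three triples in (\ref{lines})
give the following.

\begin{lemma}
\label{closing}
Given an $a$-chord of height $h$ and a $b$-chord of height $h'$, either
$o_{(h+h')/2}\in E$, or one of three lifts, determined by the endpoints of the
chords, is broken.
\end{lemma}

\begin{proof}
Take the midpoint of the endpoints over $a^+,b^+$, the midpoint of those over
$a^-,b^-$, and then the midpoint of these two points. If none of the three
lifts is broken, then all three midpoints lie in $E$.
\end{proof}

\subsection{Reduction to upward flips}
Put $V=T\,F_{a^+}([-4,4])\,F_{b^+}([-4,4])$.

\begin{lemma}
\label{reduce}
$m(T)\lesssim m(V)+\eta+\eps/\eta$.
\end{lemma}

\begin{proof}
For $x\in\{a^\pm,b^\pm\}$, let $G_x$ be the condition
``$x_4,x_{-4}\notin E$''. We claim that
\begin{equation}
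\label{fifth}
m(TG_x)\leq\tfrac15m(T)+O(\eps)\,.
\end{equation}
Take $x=a^+$; the other cases are the same. The points $a^+_{\pm4}$ and $p_0$
span a plane parallel to $\R^2\subset\C^2$, in which every line is horizontal.
Rotations of this plane about $p_0$ extend to elements of $U(n)$, and these
fix the three points of $T$. Rotating the segment $[a^+_{-4},a^+_4]$ through
multiples of $2\pi/5$ gives five segments and five conditions
$G_1,\ldots,G_5$. The events $TG_i$ have the same mass up to $\eps^{10}$.

Two of the segments have outer unit normals $v,v'$ at an angle
$\phi\in\{2\pi/5,4\pi/5\}$. With $p_0$ as origin, the points
$\pm2(v-v')/(1-\cos\phi)$ lie one on each segment, at distance
$2\cot(\phi/2)<3$ from the midpoints. If all four endpoints are outside $E$
and $p_0\in E$, then one of three horizontal triples is broken: one on each
segment, and one through $p_0$. So $m(TG_iG_j)\lesssim\eps$ for $i\neq j$.
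Since
$$
\sum_i1_{TG_i}\leq1_T+\sum_{i<j}1_{TG_iG_j}
$$
involves thirteen points, (\ref{fifth}) follows.

Let $T'$ be the event that $T$ holds and none of the four conditions $G_x$
does. By (\ref{fifth}), $m(T)\leq5m(T')+O(\eps)$. On $T'$, one of the
following holds:
\begin{itemize}
\item[$(0)$] $a^+_4,a^-_{-4}\in E$, or $a^+_{-4},a^-_4\in E$;
\item[$(+)$] $a^+_4,a^-_4\in E$ and $a^+_{-4}\notin E$;
\item[$(-)$] $a^+_{-4},a^-_{-4}\in E$ and $a^+_4\notin E$.
\end{itemize}
These give $a$-chords of heights $0,4,-4$ respectively. The same alternatives
hold for $b$, so $T'$ is covered by nine cases.

In cases $(0,0)$, $(+,-)$ and $(-,+)$, the heights of the two chords have sum
zero. As $o_0\notin E$, Lemma \ref{closing} shows that these cases have mass
$O(\eps)$.

Consider case $(0,+)$. The part on which $o_{\eta/4}\in E$ has mass at most
$\rho(o_0,o_{\eta/4})\lesssim\eta$. On the other part, use (\ref{chain}) to
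replace the flip over $b^+$ by the $8/\eta$ flips $F_{b^+}([t,t+\eta])$. Given
such a flip, we have $b^+_t\notin E$ and $q_0\in E$. Hence $b^-_{-t}\in E$,
unless a lift is broken. We then have a $b$-chord of height $\eta/2$, and
Lemma \ref{closing} produces a broken lift. So this case has mass
$O(\eta+\eps/\eta)$. Case $(+,0)$ is the same.

Case $(+,+)$ is contained in $V$. The remaining three cases are obtained from
$(0,+)$, $(+,0)$ and $(+,+)$ by changing the signs of the heights.
\end{proof}

\subsection{Counting flips}
We will need to sum over flips on three lines. If each line had just one flip,
the sum over the third would cost nothing. The next lemma shows that this is
essentially the case. For a power of two $\ell\leq1$, let $\cD_\ell$ be the
set of dyadic intervals of length $\ell$ in $[-8,8]$.

\begin{lemma}
\label{count}
Let $x,y,z$ be among the nine points, and let $\eps\leq\ell\leq1$. For each
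$I,J\in\cD_\ell$, let $\De_{IJ}$ be an event on three points, of mass
$O(\eps)$. Then
$$
\sum_{I,J,K\in\cD_\ell}m\big(\De_{IJ}F_x(I)F_y(J)F_z(K)\big)
\lesssim\eps\ell^{-2}\,.
$$
\end{lemma}

\begin{proof}
Let $K$ have halves $K',K''$. Let $\De_z(K)$ be the event that the triple over
$z$ formed by the endpoints and midpoint of $K$ is broken. Checking the eight
possibilities gives
\begin{equation}
\label{split}
1_{F_z(K')}+1_{F_z(K'')}=1_{F_z(K)}+1_{\De_z(K)}\,.
\end{equation}
Let $Q(\ell_1,\ell_2,\ell_3)$ be the sum of $m(F_x(I)F_y(J)F_z(K))$ over
$\cD_{\ell_1}\times\cD_{\ell_2}\times\cD_{\ell_3}$. By (\ref{split}), halving
an argument does not decrease $Q$. Moreover, for dyadic $u\in(\ell,1]$, the
difference $Q(\frac u2,\frac u2,\frac u2)-Q(u,u,u)$ is a sum of $O(u^{-3})$
masses. Each is at most the mass of a broken horizontal triple of length $u$,
which is $O(\eps u)$ by (\ref{broken}). Summing over $u$, we get
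$$
Q(\ell,\ell,\ell)-Q(1,1,1)\lesssim\eps\ell^{-2}\,.
$$

Now apply (\ref{split}) repeatedly to the variable $K$ in the sum of the lemma.
Each application involves at most ten points. The sum becomes
$$
\begin{aligned}
&\sum_{I,J\in\cD_\ell}\ \sum_{K\in\cD_1}
m\big(\De_{IJ}F_x(I)F_y(J)F_z(K)\big)\\
&\qquad+\sum_{I,J\in\cD_\ell}\ \sum_{\ell<u\leq1}\ \sum_{K\in\cD_u}
m\big(\De_{IJ}F_x(I)F_y(J)\De_z(K)\big)\,.
\end{aligned}
$$
The first term is $O(\eps\ell^{-2})$. In the second, drop the condition
$\De_{IJ}$. What remains is $Q(\ell,\ell,\ell)-Q(\ell,\ell,1)$, which is at
most $Q(\ell,\ell,\ell)-Q(1,1,1)$.
\end{proof}

\subsection{The estimate for upward flips}
Together with Lemma \ref{reduce}, the next lemma gives (\ref{goal}), and so
completes the proof of Proposition \ref{fivedim}.

\begin{lemma}
$m(V)\lesssim\eta+\eps/\eta$.
\end{lemma}

\begin{proof}
We sort the event by the margin with which $T$ holds. For dyadic
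$\de\in[\eta,1]$, let $M_\de$ be the condition that $p_{-\de}\in E$, or
$q_{-\de}\in E$, or $o_{\de/2}\notin E$. Write $M_\de^c$ for its negation.
Then
\begin{equation}
\label{margins}
m(V)\leq m(VM_\eta^c)+\sum_{\eta\leq\de<1}m(VM_\de M_{2\de}^c)+m(VM_1)\,.
\end{equation}
The first term is at most $\rho(p_0,p_{-\eta})\lesssim\eta$.

On $VM_\de$, for one of the choices
$$
(\alpha,\beta,\gamma)=(\de,0,0),\quad(0,\de,0),\quad(0,0,\de/2)\,,
$$
we have $p_{-\alpha},q_{-\beta}\in E$ and $o_\gamma\notin E$. We treat the
three choices separately. In each, $\alpha+\beta+2\gamma=\de$. By
(\ref{chain}), we may replace the two flips in $V$ by
\begin{equation}
\label{twoflips}
F_{a^+}([s,s+\de])\,F_{b^+}([t,t+\de])
\end{equation}
and sum over $s,t\in\de\Z\cap[-4,4)$. Given (\ref{twoflips}), we have
$a^-_{-s-2\alpha},b^-_{-t-2\beta}\in E$, unless a lift is broken. This gives
chords of heights $\de/2-\alpha$ and $\de/2-\beta$, whose mean is $\gamma$. By
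Lemma \ref{closing}, one of five lifts must be broken. Taking $\de=1$, we get
$m(VM_1)\lesssim\eps$.

It remains to prove that for $\eta\leq\de<1$,
\begin{equation}
\label{onescale}
m(VM_\de M_{2\de}^c)\lesssim\eps/\de\,.
\end{equation}
The argument just given yields only $\eps/\de^2$. We gain a factor $\de$ by
keeping track of flips. The condition $M_{2\de}^c$ gives
$p_{-2\de},q_{-2\de}\notin E$, and in particular the flip $F_p([-2\de,0])$.
Put $u=(s+t)/2$. Starting from (\ref{twoflips}), make the following deductions
in order. Each holds unless one of at most two lifts of the indicated triple
is broken.

\smallskip
\begin{center}
\begin{tabular}{c|l|c}
triple&deduction&flips retained\\ \hline
$a^+p\,a^-$&$F_{a^-}([-s-5\de,-s-2\alpha])$&$p,\ a^+;\ b^+$\\
$b^+q\,b^-$&$F_{b^-}([-t-5\de,-t-2\beta])$&$p,\ b^+;\ a^+$\\
$a^+c^+b^+$&$F_{c^+}([u,u+\de])$&$a^+,\ b^+;\ p$\\
$a^-c^-b^-$&$c^-_{-u-\alpha-\beta}\in E$&$a^-,\ b^-;\ p$\\
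$c^+o\,c^-$&$o_\gamma\in E$&$p,\ c^+;\ a^+$
\end{tabular}
\end{center}
\smallskip

\noindent
For instance, the first row uses the lifts
$(a^+_s,p_{-\alpha},a^-_{-s-2\alpha})$ and
$(a^+_{s+\de},p_{-2\de},a^-_{-s-5\de})$. The last deduction is false, so some
deduction is the first to fail. At that point a lift in its row is broken, and
we already have flips over the three points in the last column. The argument
involves six points over $p,o,q$, two over each of $a^\pm,b^\pm,c^+$, and one
over $c^-$. This makes seventeen, so it passes to masses.

Thus the left side of (\ref{onescale}) is bounded by boundedly many sums
$\sum_{s,t}m(P_{s,t})$. Here $P_{s,t}$ is the event that a specified lift in
one row is broken and the three flips retained in that row occur. Let
$P_{s,t,\tau}$ be this event with all heights raised by $\tau$. By 2) of Lemma
\ref{avg},
\begin{equation}
\label{translate}
\sum_{s,t}m(P_{s,t})\leq\de\sum_{\tau\in\de\Z\cap[0,1)}\ \sum_{s,t}
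m(P_{s,t,\tau})+O(\de^{-2}\eps^{10})\,.
\end{equation}
Up to fixed offsets, the flips over $p,a^\pm,b^\pm,c^+$ now lie at heights
$$
\tau,\qquad\tau\pm s,\qquad\tau\pm t,\qquad\tau+u\,.
$$
In each row of the table, the heights of the three retained flips determine
$(s,t,\tau)$, and the heights of the first two determine the lift.

Each of these flips is on an interval of length at most $5\de$, with endpoints
in $\frac\de2\Z$. Use (\ref{chain}) to subdivide into intervals of length
$\de/2$. For each of the boundedly many choices of position of the three
subintervals, we get part of a sum as in Lemma \ref{count}, with $\ell=\de/2$.
Hence the triple sum in (\ref{translate}) is $O(\eps\de^{-2})$. This proves
(\ref{onescale}), and the lemma follows from (\ref{margins}).
\end{proof}

\section{Proofs of the main theorems}
\label{proofs}

\subsection{Differentiation}

\begin{proof}[Proof of Theorem \ref{main}]
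By Lemma \ref{fivewheel}, we may assume that $Y$ satisfies $(W_N)$ for
infinitely many odd $N$. Let $L$ be the Lipschitz constant of $f$. Embed
$f(\Omega)$ isometrically in $\ell^\infty$, and extend $f$ coordinatewise to an
$L$-Lipschitz map $\H\to\ell^\infty$. Let $x\in\Omega$ be a density point of
$\Omega$ at which Theorem \ref{pauls} holds.

Since $\rho_{x,r}\leq Ld$, every sequence $r\to0$ has a subsequence along
which $\rho_{x,r}$ converges locally uniformly to a pseudometric $\rho$. On
horizontal pairs, $\rho(y,y')=\|\pi(y)-\pi(y')\|_x$. Since $x$ is a density
point, each point of $\H$ is a limit of points of $S_{1/r}(x^{-1}\Omega)$. So
$\rho$ satisfies each $(W_N)$ which $Y$ does.

Fix such an $N$, a point $y\in\H$ and $h>0$. Put $\lambda=\sqrt{Nh}$, and let
$A_\theta$ be the rotation of $\H^1\subset\H$ through the angle $\theta$. For
$w,w'\in\H^1$, define
$$
\bar\rho(w,w')=\frac1{2\pi\lambda}\int_0^{2\pi}
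\rho\big(yS_\lambda A_\theta w,\,yS_\lambda A_\theta w'\big)\,d\theta\,.
$$
This pseudometric satisfies $(W_N)$. On horizontal pairs it equals $\sigma d$,
for a constant $\sigma\leq L$. The rotations fix the center, so Proposition
\ref{star}, with $\eps=0$, gives
\begin{equation}
\label{oneN}
\rho\big(y,y\cdot(0,h)\big)=\lambda\,\bar\rho\big(e,(0,1/N)\big)
\leq12L\sqrt{h/N}\,.
\end{equation}
Letting $N\to\infty$, we find that $\rho$ vanishes on each coset of the
center. Any pair can be made horizontal by moving one of its points along such
a coset. Hence $\rho(y,y')=\|\pi(y)-\pi(y')\|_x$ for all pairs. The limit does
not depend on the subsequence, and (\ref{diff}) follows.
\end{proof}

Let $U\subset\H$ be open and let $Z$ be a Banach space. Following \cite{CK1},
a map $f\in L^1(U,Z)$ has {\it bounded variation} if it is an $L^1$ limit of
locally Lipschitz maps $f_i$ with $\sup_i\int_U\operatorname{Lip}f_i<\infty$.

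\begin{corollary}
\label{bv}
Suppose that $f$ has bounded variation, and takes values in a subset
$Y\subset Z$ as in Theorem \ref{main}. Then for almost every $x\in U$ there is
a seminorm $\|\cdot\|_x$ such that
$\rho_{x,r}(y,y')\to\|\pi(y)-\pi(y')\|_x$ in $L^1(B_1(e)\times B_1(e))$.
\end{corollary}

\begin{proof}
Let $\mu$ be a weak limit of the measures with densities
$\operatorname{Lip}f_i$. Then $f$ satisfies the Poincar\'e inequality with
$\mu$ in place of the gradient. By the usual maximal function estimate
\cite{HK}, almost all of $U$ is covered by countably many measurable sets on
which $f$ is Lipschitz. Let $x$ be a density point of one of them, at which
Theorem \ref{main} holds and $\mu(B_r(x))=O(r^{2n+2})$. Almost every point is
of this kind. Then $\rho_{x,r}$ converges in measure.

For small $r$, the real functions $u_r=\rho_{x,r}(e,\cdot)$ have uniformly
bounded variation on a fixed ball, and are uniformly bounded on half of
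$B_1(e)$. By the Sobolev-Poincar\'e inequality \cite{HK}, they are bounded in
$L^p(B_1(e))$ for some $p>1$. Since $\rho_{x,r}(y,y')\leq u_r(y)+u_r(y')$, the
functions $\rho_{x,r}$ are uniformly integrable, and the corollary follows.
\end{proof}

When $Y=L^1$, the limiting seminorm is induced by a map to $L^1$, and so is a
superposition of half-space cuts. Thus Corollary \ref{bv} contains the
differentiation theorem of \cite[Section 10]{CK1}.

\subsection{Distortion}

\begin{proof}[Proof of Theorem \ref{rates}]
Only the lower bounds remain, and we may assume that $R$ is large. Apply Lemma
\ref{avg} with $D=D_k(\Gamma_R)$.

Let $n=1$ and $k=5$. Choose an odd $N\asymp\eps^{-1/2}$. By Lemma
\ref{fivewheel}, (\ref{speed}) and Proposition \ref{star},
$$
\frac{N^{-1/2}}{D}\lesssim\rho\big(e,(0,1/N)\big)
\lesssim\frac1N+N\eps\lesssim\frac1N\,.
$$
Hence $D\gtrsim N^{1/2}\asymp(\log R)^{1/4}$.

Let $n\geq2$ and $k=17$. By Proposition \ref{fivedim},
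$1/D\lesssim\rho(e,(0,1))\lesssim\sqrt\eps$. Hence $D\gtrsim(\log R)^{1/2}$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{sparsest}]
Put $D=D_{17}(\Gamma_R)\asymp(\log R)^{1/2}$. By linear programming duality,
there are weights $c,w\geq0$ with $\sum cd=1$ and $\sum wd=D$, such that
$\sum c\rho\geq\sum w\rho$ for all $\rho$ of level $17$. Thus
$1\leq\val_{17}\leq\val_{L^1}$. The embedding of \cite{Ass} gives
$\val_{L^1}\lesssim(\log R)^{1/2}/D\lesssim1$. The metric of \cite{LN} gives
$\val_{\rm GL}\lesssim1/D$.
\end{proof}

\begin{remark}
Suppose only that every $N+2$ points of $Y$ embed isometrically in $L^1$, with
no consistency between the embeddings. Then $(W_N)$ holds. By (\ref{oneN}), an
$L$-Lipschitz map $\H\to Y$ has upper derivative at most $4L/\sqrt N$ along
the center, almost everywhere. We do not know whether this hypothesis, for a
single $N$, implies full collapse.
\end{remark}

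\begin{remark}
The level is optimal in Theorem \ref{main} and in 1) of Theorem \ref{rates}.
In 2), the rate is optimal, but we do not claim that the level is. For
$n\geq2$ and $5\leq k\leq16$, the proof of 1) gives only
$D_k(\Gamma_R)\gtrsim(\log R)^{1/4}$.
\end{remark}

\end{document}
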